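# The Atiyah–Hirzebruch theorem for twisted proper Lie groupoids

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\Gamma\rightrightarrows\Gamma_0$ be a proper Lie groupoid, Hausdorff and second countable, with stack $\mathfrak X$ and orbit space $|\mathfrak X|$. Let $\tilde\Gamma$ be a central extension by the circle $\mathbb T$, with stack $\tilde{\mathfrak X}$ and class $\alpha\in H^3(\mathfrak X,\mathbb Z)$. Every class arises this way, up to Morita equivalence. Let $A=C_c^\infty(\Gamma,\alpha)$ be the twisted convolution algebra. The twisted K-theory $K^*_\alpha(\mathfrak X)$ is the K-theory of its $C^*$-completion [TXL].

Tu and Xu [TX1] asked which twisted cohomology of a differentiable stack makes the Chern character an isomorphism. The best previous results I know are the following.

* For finite isotropy groups the question is settled, by Baum–Connes [BC], Mathai–Stevenson [MS] and Tu–Xu [TX1].
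* For untwisted compact group actions, Block–Getzler [BG] describe $K_G^*(M)\otimes_{R(G)}C^\infty(G)^G$ by differential forms, extending [BBM]; see also [DV]. Dimakis–Melrose [DM] obtain a delocalized model by resolving the action.
* For twisted compact group actions, Freed–Hopkins–Teleman [FHT] compute the completion at each conjugacy class. Tu–Xu [TX2] introduce local complexes and conjecture a global theorem.
* For general proper groupoids, Pflaum–Posthuma–Tang [PPT] reduce untwisted Hochschild homology to linear actions. They prove Brylinski's conjectural description of it for circle actions.

We answer the question for all proper Lie groupoids and all twists. Section 2 constructs complexes of differential forms
$$\mathcal A^{\exp}(\mathfrak X,\alpha)\subset\mathcal A^\infty(\mathfrak X,\alpha),\qquad D=d-\iota .$$
The first consists of forms of exponential type in the Lie algebra variable. This growth condition removes the need for completion or extension of scalars.

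**Theorem A.** The Chern character is an isomorphism
$$K^*_\alpha(\mathfrak X)\otimes\mathbb C\cong H^*(\mathcal A^{\exp}(\mathfrak X,\alpha),D).$$

**Theorem B.** There are isomorphisms
$$HH_k(A)\cong H_k(\mathcal A^\infty(\mathfrak X,\alpha),\iota),\qquad HP_*(A)\cong H^*(\mathcal A^\infty(\mathfrak X,\alpha),D).$$
The first is $C^\infty(|\mathfrak X|)$-linear. The second takes Connes' Chern character on $K_0(A)$ to that of Theorem A.

**Theorem C.** Let a compact Lie group $G$ act on a compact manifold $M$. Let $(Y,L)$ be an equivariant bundle gerbe of class $\alpha$. The local complexes of [TX2] glue to a complex $\mathcal A^\infty_G(M,L)$, and the Chern character gives
$$K^*_{G,\alpha}(M)\otimes_{R(G)}C^\infty(G)^G\cong H^*(\mathcal A^\infty_G(M,L))\cong HP^G_*(C_c^\infty(Y\times_MY,L)).$$
The subcomplex of exponential type computes $K^*_{G,\alpha}(M)\otimes\mathbb C$.

These are the isomorphisms conjectured in [TX2, §5], with two changes. The flat gluing maps conjectured there do not exist in general, and we supply the correct, non-flat ones. We also construct our own cyclic character in place of their maps $\tau_g$.

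Brylinski's conjecture would replace the $\iota$-homology in Theorem B by basic relative forms on the inertia space. This is not possible.

**Theorem D.** Brylinski's conjecture [Br, PPT] is false for $SU(2)$ acting on $S^8=\mathbb H^2\cup\{\infty\}$.

## 2. The complexes

### Bouquets

Let a compact Lie group $G$ act on a manifold $P$ on the left. Write $\mathcal L_X$ for the derivative of the action on sections, and $\iota_X$ for contraction with $X_P=\frac d{dt}\big|_0e^{-tX}p$. Superscripts denote fixed sets and centralizers. Thus $P^{g,S}$ is the zero set of $S_P$ in $P^g$.

By the slice theorem, the elements $ge^S$ with $S\in\mathfrak g^g$ small form a slice for conjugation. For such $S$ we have $G^{ge^S}=G^{g,S}$, and $P^{ge^S}=P^{g,S}$ near any given compact set.

A *bouquet* [BG, DV] is a $G$-invariant family $(\omega_g)_{g\in G}$ of germs at $0$ of smooth maps $\mathfrak g^g\to\Omega(P^g)$ satisfying
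$$\omega_{ge^S}(X)=\omega_g(S+X)|_{P^{g,S}}\qquad(S\in\mathfrak g^g\text{ small},\ X\in\mathfrak g^{g,S}).\tag1$$
We require all $\omega_g$ to be supported in one compact subset of $P$.

We say that $\omega$ has *exponential type* if each $\omega_g$ extends to an entire map on $\mathfrak g^g_{\mathbb C}$ and each continuous seminorm of $\omega_g(X)$ is $O(e^{c|X|})$ for some $c$.

Denote the two spaces by $\mathcal A_G^\infty(P)\supset\mathcal A_G^{\exp}(P)$. The letter $\mathcal A$ alone means either. Both are graded by form degree and carry the anticommuting differentials $d$ and $(\iota\omega)_g(X)=\iota_X\omega_g(X)$.

**Lemma 1.** $\mathcal A^\infty_G(\mathrm{pt})=C^\infty(G)^G$ and $\mathcal A^{\exp}_G(\mathrm{pt})=R(G)\otimes\mathbb C$.

*Proof.* By (1), $\omega_g(X)=f(ge^X)$ for a smooth class function $f$. Characters have exponential type. Conversely, suppose $f$ has exponential type, and let $C$ be a component of $G$. Choose $h\in C$ and a torus $T\subset G^h$ such that $hT$ meets every $G^0$-conjugacy class in $C$ [Se, §1].

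The function $X\mapsto f(he^X)$ on $\mathfrak t$ is everywhere real analytic, so it equals the entire function $\omega_h|_{\mathfrak t}$. It is periodic and of exponential type, hence a trigonometric polynomial. Thus $u=f|_{hT}\in\mathcal O(hT)$, where $\mathcal O$ denotes regular functions on the complexification.

The ring $\mathcal O(hT)$ is finite over the normal domain $\mathcal O(C)^{G^0}$ [Se, §3]. Consider the fibre of the corresponding finite map through a point of $hT$. All characters of $G$ are constant on it. Its points therefore have unimodular eigenvalues in a faithful representation, so they lie in $hT$ and are conjugate in $G$. Hence $u$ is constant on the fibre.

It follows that $u$ agrees on a dense subset of $hT$ with its normalized field trace. By normality this trace lies in $\mathcal O(C)^{G^0}$. So $f$ is regular on every component. ∎

Let $\mathfrak n\subset\mathfrak g$ be a $G$-invariant ideal acting locally freely on $P$. Call $\omega$ *basic* if $\iota_T\omega_g=0$ and $\omega_g(X+T)=\omega_g(X)$ for $T\in\mathfrak n^g$. The next lemma adapts Cartan's homotopy to bouquets.

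**Lemma 2.** The basic bouquets are a deformation retract of $\mathcal A_G(P)$, both for $D$ and for $\iota$. The retraction and homotopy are $C^\infty(P)^G$-linear.

*Proof.* Put $D_u=ud-\iota$, with $u\in\{0,1\}$. Choose an invariant form $\theta\in\Omega^1(P,\mathfrak n)$ with $\iota_T\theta=T$ for $T\in\mathfrak n$. On $P^g$ it takes values in $\mathfrak n^g$.

Write $u\,d\theta=\Theta+q$, with $\Theta$ horizontal and $q$ quadratic in $\theta$. Let $r_t$ be the algebra endomorphism that fixes horizontal forms and multiplies $\theta$ by $t$. Put
$$x=X-\iota_X\theta+\Theta,\qquad y=\iota_X\theta-\Theta+q,$$
and for $0\le t\le1$ define
$$(\Phi_t\omega)_g(X)=(r_t\omega_g)(x+ty-t^2q),\qquad (h\omega)_g=\sum_a\theta^a\partial_a\omega_g .$$
Here $a$ indexes a basis of $\mathfrak n^g$. The substitution is made pointwise on $P^g$, by finite Taylor expansion in the 2-forms.

On $P^{g,S}$ we have $\iota_S\theta=0$, so both operators preserve (1). On compact sets $\iota_X\theta$ and its derivatives are $O(|X|)$. So both are defined on germs and, by Cauchy's estimates, preserve exponential type.

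The substitution $\Phi_t$ sends $x,y,q$ to $x,ty,t^2q$. Hence $\Phi_s\Phi_t=\Phi_{st}$ and $\Phi_1=1$. Moreover $\Phi_0$ is a projection onto the basic bouquets. The derivative of $\Phi_t$ at $t=1$ is
$$N=\sum_a\big((\iota_X\theta^a-u\,d\theta^a)\partial_a+\theta^a\iota_a\big)=-(D_uh+hD_u).$$
Thus $t\partial_t\Phi_t=N\Phi_t=\Phi_tN$. Since $N$ commutes with $D_u$ on bouquets, $\Phi_{t/s}D_u\Phi_s$ is independent of $s\in[t,1]$. So $\Phi_t$ commutes with $D_u$.

Finally, $\Phi_th$ is divisible by $t$. Therefore $-\int_0^1\Phi_th\,dt/t$ is a homotopy between $1$ and $\Phi_0$. ∎

**Corollary 3.** Let $P'\to P$ be a $G$-equivariant principal bundle with compact structure group $K$. Then the pullback $\mathcal A_G(P)\to\mathcal A_{G\times K}(P')$ is an injective $C^\infty(P)^G$-linear homotopy equivalence.

*Proof.* We identify its image with the $\mathfrak k$-basic bouquets. Horizontal lifting shows that $P'^{(g,k)}$ is a principal $K^k$-bundle over a union of components of $P^g$. These unions cover $P^g$, and only finitely many conjugacy classes of $k$ occur over a compact set. So a basic bouquet descends to germs on each $P^g$.

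A point of $P'^{(g,k)}$ over $P^{g,S}$ is a zero of $(S,T)$, where $T=-\iota_S\theta$ is small when $S$ is. The map $P'^{(g,k),(S,T)}\to P^{g,S}$ is a submersion. Hence (1) descends too. ∎

### Passage to stacks

A *chart* over an open set $U\subset|\mathfrak X|$ is a presentation $\tilde{\mathfrak X}|_U\simeq[P/G]$, with $G$ compact, in which $\mathbb T$ is a central circle of $G$ acting trivially on $P$. On a chart we use only bouquets of *weight one*, meaning $\omega_{zg}=z\omega_g$ for $z\in\mathbb T$. The maps above preserve this condition.

By the linearization theorem [CS], every point has a *linear chart* $(V,\tilde H)$. Here $\tilde H$ is its isotropy group in $\tilde\Gamma$, and $V$ is a representation of $\tilde H/\mathbb T$.

An *atlas* consists of:

* a locally finite open cover $(U_a)$ of $|\mathfrak X|$;
* charts $(P_J,G_J)$ over the finite intersections $U_J$;
* transitive maps $P_{J'}\to P_J|_{U_{J'}}$ over $\tilde{\mathfrak X}$, for $J\subset J'$, each as in Corollary 3 with $G_{J'}=G_J\times K$.

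Any locally finite covering family of charts generates an atlas, by taking fibre products over $\tilde{\mathfrak X}$ and products of groups. Two atlases combine into one in the same way.

Bouquets on $P_J$ are the compactly supported sections of a fine sheaf on $U_J$. Form the sheaf on $|\mathfrak X|$ whose sections are locally bouquets on some $P_J$, identified under pullback. Define $\mathcal A(\mathfrak X,\alpha)$ as its space of compactly supported sections.

For locally closed $Z\subset|\mathfrak X|$, let $\mathcal A(Z)$ be the compactly supported sections of the restricted sheaf. If $Z$ is closed in an open set $U$, this is $\mathcal A(U)/\mathcal A(U\setminus Z)$.

By a *theory* we mean graded groups $h(Z)$, for locally closed $Z$, with natural long exact sequences for closed subsets and their complements. We require continuity for decreasing intersections of compact sets and for increasing unions of open sets. The homology of $\mathcal A(Z)$ is a theory.

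**Lemma 4.** A morphism of theories that is bijective on points is bijective on all compact sets and all open sets.

*Proof.* Let $Z$ be compact and $f:Z\to[0,1]$ continuous, and assume bijectivity on the fibres of $f$. A subdivision $0=t_0<\dots<t_m=1$ gives a Mayer–Vietoris sequence
$$\cdots\to h(Z)\to\bigoplus_ih(f^{-1}[t_{i-1},t_i])\to\bigoplus_{0<i<m}h(f^{-1}(t_i))\to\cdots .$$
Take the direct limit over subdivisions. The morphism is bijective on the third term.

It is also bijective on the second. A class lifts on each fibre, hence near each fibre by continuity, hence on all intervals of a fine subdivision. Injectivity is proved in the same way. The five lemma now gives bijectivity on $Z$.

Every compact $Z$ embeds in some $\mathbb R^n$, because invariant polynomials embed each $V/\tilde H$. Apply the argument one coordinate at a time. Relatively compact open sets follow from the exact sequence, and all open sets by continuity. ∎

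By Corollary 3 and Lemma 4, the homology of $\mathcal A(\mathfrak X,\alpha)$ does not depend on the atlas, for either differential.

To compute a stalk, use a linear chart centred at $x$ and contract $V$ radially. Lemma 1 gives
$$H(\mathcal A^{\exp}(\{x\}),D)=R_1(\tilde H),\qquad H(\mathcal A^\infty(\{x\}),D)=R_1^\infty(\tilde H),\tag2$$
both in even degree. Here $R_1$ is the complex span of the weight-one characters, and $R_1^\infty$ is the space of smooth weight-one class functions.

## 3. Proof of Theorem A

There may be no nonzero global twisted vector bundles, so we represent K-theory using local ones.

### Kernel algebras

Let $Y\to\Gamma_0$ be a $\Gamma$-equivariant submersion. Let $E\to Y$ be a Hermitian $\tilde\Gamma$-equivariant vector bundle on which $\mathbb T$ acts with weight one. Put $\mathcal E_x=C_c^\infty(Y_x,E\otimes|\Lambda|^{1/2})$.

Let $\mathcal K(Y,E)$ be the algebra of invariant operators on $\mathcal E$ whose kernels on $Y\times_{\Gamma_0}Y$ are smooth and compactly supported modulo $\Gamma$. Its completion in the norm $\sup_x\|a_x\|$ is a $C_0(|\mathfrak X|)$-algebra. The fibre at $x$ consists of the $\tilde H$-invariant compact operators on $L^2(Y_x,E)$.

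Locally on $\Gamma_0$, an element $a$ is a smooth family of smoothing operators on a fixed manifold. The identity $(1-a)^{-1}=1+a+a(1-a)^{-1}a$ shows that resolvents, and hence holomorphic functional calculus, preserve smoothness and the support condition.

We use two examples.

1. For $Y=\Gamma$ and $E=\tilde\Gamma\times_{\mathbb T}\mathbb C$ we get $A$. This fixes our sign convention for $\alpha$.
2. Choose countably many weight-one vector bundles $E_i$ on open substacks $\tilde{\mathfrak X}|_{W_i}$, such that every irreducible weight-one representation of every isotropy group occurs in some fibre. Linear charts and Frobenius reciprocity supply such bundles. For $Y=\coprod_i\Gamma_0|_{W_i}$ we get the algebra
$$A'=\bigoplus_{i,j}C_c^\infty\big(\mathfrak X|_{W_i\cap W_j},\operatorname{Hom}(E_j,E_i)\big).$$

Both are corners of the kernel algebra of the disjoint union. After completion they are full in every fibre, hence full. Thus $K^*_\alpha(\mathfrak X)=K_*(\overline{A'})$. We write $K^*(Z)=K_*(\overline{A'}|_Z)$, which is a theory.

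### Connections

Over a chart $(P,G)$, a *connection* on $(Y,E)$ is an invariant $C^\infty(P)$-linear lift of vector fields on $P$ to infinitesimal automorphisms of the pullback of $(Y,E)$. It defines a covariant derivative $\nabla$ on $\mathcal E$. Put
$$\mu(X)=\mathcal L_X-\nabla_{X_P},\qquad F(X)=(\nabla-\iota_X)^2+\mathcal L_X=\nabla^2+\mu(X).$$

Choose a connection $\nabla^a$ over each $P_{\{a\}}$, and a partition of unity $(\rho_a)$ subordinate to the atlas. Near any point, $\sum\rho_a\nabla^a$ is a connection over some $P_J$. These local connections agree under pullback, so natural expressions in them are global sections of our sheaf.

For a finite-rank bundle the Chern form is
$$\operatorname{ch}(E,\nabla)_g(X)=\operatorname{Tr}\big(ge^{F(X)}\big)\big|_{P^g}.$$
It is closed by the Bianchi identity $[\nabla-\iota_X,F(X)]=0$. It has weight one. It has exponential type because $F$ is affine in $X$. It satisfies (1) because on $P^{g,S}$
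$$e^{tF(S+X)}=e^{tS}e^{tF(X)}.\tag3$$

### The Chern character

Every class in $K^0(Z)$ has the form $[p]-[p_0]$. Here $p_0$ is a scalar projection, and $p$ is a projection such that $p-p_0$ is an $n\times n$ matrix of compactly supported germs along $Z$ of sections of $A'$. To see this, approximate by a smooth self-adjoint element and take its spectral projection on the open set where $\frac12$ is not in the spectrum. The same argument smooths homotopies.

Near $x\in Z$, choose a finite set $I$ of indices $i$ with $x\in W_i$, containing all indices that occur in the germ of $p-p_0$. With $E_I=\bigoplus_{i\in I}E_i$, put
$$\operatorname{ch}(p)=\operatorname{ch}(pE_I^n,p\nabla)-\operatorname{ch}(p_0E_I^n,\nabla).\tag4$$
Enlarging $I$ adds the same summand to both terms. So (4) defines a cocycle in $\mathcal A^{\exp}(Z)$. By Stokes' formula on $\mathfrak X\times[0,1]$, its class is homotopy invariant and independent of the connection. It is natural for open and closed inclusions.

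Define ch on $K^{-n}(Z)=K^0(Z\times\mathbb R^n)$ by integrating over $\mathbb R^n$. This integration is a quasi-isomorphism by the Poincaré lemma. Formula (4) is multiplicative under tensoring with a bundle on $S^2$. Hence ch commutes with Bott periodicity up to a nonzero constant.

For $Z'\subset Z$ closed, put $C=Z\times\{0\}\cup Z'\times[0,1)$. Both theories vanish on $Z'\times[0,1)$. In both, the connecting map is, up to a universal sign,
$$h(Z'\times(0,1))\longrightarrow h(C)\xleftarrow{\ \cong\ }h(Z\setminus Z').$$
Both arrows come from open inclusions. So ch is a morphism of theories, up to constants that do not affect Lemma 4.

At a point, $K^1=0$ and $K^0\otimes\mathbb C=R_1(\tilde H)$. Under (2), ch sends a representation to its character. Lemma 4 proves Theorem A. ∎

## 4. Proof of Theorem B

Tensor products are completed so that $A^{\otimes k}$ consists of the compactly supported smooth sections over $\Gamma^k$. Put $C_k(A)=A^{\otimes(k+1)}$. Put $\bar C_0=A$, and $\bar C_k=A^+\otimes A^{\otimes k}$ for $k>0$, where $A^+$ is the unitization. Periodic cyclic homology is the homology of $\prod_k\bar C_k$. We use the differential $B-b$, which is conjugate to $B+b$ up to sign.

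### Step 1. The character

For any kernel algebra with a connection, we use the formula of Jaffe–Lesniewski–Osterwalder [JLO]:
$$\tau(a_0,\dots,a_k)_g(X)=\int_{\Delta^k}\operatorname{Tr}\big(g\,a_0e^{t_0F(X)}[\nabla,a_1]e^{t_1F(X)}\cdots[\nabla,a_k]e^{t_kF(X)}\big)\,dt .$$
The operator $\mu(X)$ is a vertical infinitesimal automorphism. For small $X$, its flow exists up to time one on the compact sets involved. The exponential $e^{tF(X)}$ is then a finite Duhamel series in $\nabla^2$. So the formula defines a smooth germ. By (3) and invariance of the $a_i$, these germs form a weight-one bouquet.

Apply $D$, using the Bianchi identity and $[\nabla-\iota_X,[\nabla,a]]=[F(X),a]$. The term differentiating $a_0$ is $\tau B$, by cyclicity of the trace. In the other terms use
$$\int_0^te^{sF}[F,a]e^{(t-s)F}ds=e^{tF}a-ae^{tF}.$$
By the Leibniz rule they sum to $-\tau b$. Thus $D\tau=\tau(B-b)$.

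Write $\tau=\sum_{j\ge0}\tau^j$, where $\tau^j$ sends $k$-chains to $(k+2j)$-forms. Then $\iota\tau^0=\tau^0b$.

A path of connections gives a chain homotopy by integration over $[0,1]$. This homotopy sends $k$-chains to forms of degree at least $k+1$. So the homotopy classes of both $\tau$ and $\tau^0$ are independent of the connection.

Steps 2 and 3 show that $\tau^0:C(A)\to(\mathcal A^\infty(\mathfrak X,\alpha),\iota)$ is a quasi-isomorphism.

### Step 2. Reduction to a linear chart

This step is a variant of arguments in [CM, PPT]. For open $O_1,O_2\subset\Gamma_0$, let $[O_1,O_2]\subset A$ consist of the sections supported in $t^{-1}O_1\cap s^{-1}O_2$.

Suppose $O_1$ lies in the saturation of an open set $O$. We claim that multiplication has a bounded section
$$\sigma:[O_1,O_2]\to[O_1,O]\otimes[O,O_2]$$
that commutes with right multiplication.

Since $A$ is a direct factor of the convolution algebra of $\tilde\Gamma$, we may ignore the twist. Choose a smooth map $r(\gamma,y)\in s^{-1}(y)$, defined near $\{y=s\gamma\}$, with $r(\gamma,s\gamma)=\gamma$. Choose a partition of unity $(\phi_j)$ on $O_1$ with compact supports. Choose functions $c_j(\gamma,y)$, compactly supported where $r$ is defined and $\gamma\in t^{-1}O_1\cap s^{-1}O$, such that $\int_{t\gamma=x}c_j(\gamma,s\gamma)=1$ for $x\in\operatorname{supp}\phi_j$. Then
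$$\sigma(a)(\gamma,\gamma')=\sum_jc_j(\gamma,t\gamma')\,(\phi_ja)\big(r(\gamma,t\gamma')\gamma'\big)$$
is such a section.

Applying $\sigma$ to the first factor contracts the augmented bar complex
$$[O_1,O]\otimes[O,O]^{\otimes\bullet}\otimes[O,O_2]\to[O_1,O_2].\tag5$$
In particular, $C(A)\to(\bar C,b)$ is a quasi-isomorphism. The section $\sigma$ and its mirror image also show that $A$ is projective as a right and as a left module.

Let $U$ be the image of $O$ in $|\mathfrak X|$, and let $A_U$ be the ideal of elements supported over $U$. We claim that the inclusion
$$C([O,O])\to C(A,A_U)=A_U\otimes A^{\otimes\bullet}\tag6$$
is a quasi-isomorphism. Use the standard double complexes for Morita invariance, with their factors arranged on a circle:
$$[O,\Gamma_0]\otimes A^{\otimes q}\otimes[\Gamma_0,O]\otimes[O,O]^{\otimes p}\ \subset\ A_U\otimes A^{\otimes q}\otimes A\otimes A^{\otimes p}.$$
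By (5), both augmentations of each double complex are quasi-isomorphisms. Under augmentation in $p$, the inclusion covers the identity of $C(A,A_U)$. Under augmentation in $q$, it covers (6). This proves the claim.

The map $\tau^0$ is linear over $C^\infty(|\mathfrak X|)$, acting on $a_0$. By a partition of unity, it suffices to treat $C(A,A_U)\to\mathcal A^\infty(U)$ when $U$ has a linear chart $(V,G)$. By (6) we may replace $\Gamma$ by its restriction over $U$.

Now pass to the equivalent groupoid with objects $\Gamma_0|_U\sqcup V$, and apply (6) to each of the two parts. This reduces us to $\tilde\Gamma=G\ltimes V$. We may use the single chart $V$ and any connection. The weight-one map is a retract of the corresponding map for the whole crossed product, so we drop the weight condition.

### Step 3. The linear case

Here we follow Brylinski and Block–Getzler [Br, BG]. View $A=C_c^\infty(V)\rtimes G$ as the equivariant functions from $V$ to the smoothing operators on $G$. Take $\nabla=d$, so that $F(X)$ is the action of $X$ on $C^\infty(G)$.

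In every gap of the bar resolution, average over the action $a\otimes a'\mapsto ag\otimes g^{-1}a'$ of $G$ by multipliers. This is an idempotent bimodule chain map covering the identity of $A$. Its kernel is a linearly contractible, bounded below complex of projective bimodules. It is therefore contractible as a complex of bimodules.

Thus $C(A)$ is equivalent to its averaged summand. Moving all group variables into one gap identifies this summand with $C_c^\infty(G\times V^{k+1})^G$, through
$$\varphi(h;v_0,\dots,v_k)=\operatorname{Tr}\big(h\,a_0(v_0)\cdots a_k(v_k)\big).$$
The face maps identify adjacent $v_i$, except for the last, which sets $v_k=hv_0$.

In these terms, $(\tau^0\varphi)_g(X)$ is obtained as follows. Pull back $d_{v_1}\cdots d_{v_k}\varphi(ge^X;\cdot)$ along
$$V^g\ni v\mapsto(v,e^{s_1X}v,\dots,e^{s_kX}v),$$
and integrate over $0\le s_1\le\dots\le s_k\le1$.

This map is $C^\infty(G)^G$-linear, so we may take germs at the conjugacy class of $g$. By the slice theorem and a cutoff in $X$, both sides become the $G^g$-invariants of complexes of germs at $0\in\mathfrak g^g$. By averaging, it suffices to work before taking invariants.

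Dropping the support conditions in $v_1,\dots,v_k$ does not change homology, by excision for the ideal $C_c^\infty(V)\subset C^\infty(V)$, which has local units. By Connes' Koszul resolution [Co], antisymmetrization is then a quasi-isomorphism onto this complex from the complex of germs
$$\mathfrak g^g\to C_c^\infty(V)\otimes\Lambda V^*,$$
with differential given by contraction with $v-ge^Xv$.

For small $X$, the operator $1-ge^X$ is invertible on the orthogonal complement of $V^g$. So restriction of this Koszul complex to $V^g$ is a quasi-isomorphism.

Summing over permutations turns the simplex into a cube. Hence $\tau^0$ composed with antisymmetrization is this restriction followed by $\Lambda\big(\int_0^1e^{sX}ds\big)^*$. The last map is invertible for small $X$. This proves the Hochschild statement.

### Step 4. Cyclic homology

Suppose first that the atlas is finite, so that form degrees are bounded. The map
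$$\textstyle\sum_j u^j\tau^j:(\bar C[[u]],uB-b)\to(\mathcal A^\infty[[u]],ud-\iota)$$
is a quasi-isomorphism modulo $u$. By completeness it is a quasi-isomorphism. Inverting $u$ gives the result for $HP$.

In general, exhaust $|\mathfrak X|$ by relatively compact open sets $U$. The local computation gives $HH_k=0$ for $k>\dim\Gamma_0$, for $A$ and for every $A_U$. So $HP$ equals cyclic homology in fixed large degrees, and commutes with the union. The cohomology of $\mathcal A^\infty$ also commutes with the union.

### Step 5. Comparison of Chern characters

The algebras $A$ and $A'$ are corners of one kernel algebra. For a direct sum connection, $\tau$ commutes with both inclusions. So we may work with a projection $p$ over $A'$.

Locally, $\tau$ of Connes' character is the difference of the expressions for $p$ and $p_0$ on $E_I^n$. In the first, deform $\nabla$ linearly to $p\nabla p+(1-p)\nabla(1-p)$. Then $p$ is parallel and only the degree-zero chain contributes, which gives (4). The transgression forms do not depend on $I$, so they patch. ∎

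## 5. Proof of Theorem C

### The gluing maps

The gerbe consists of an equivariant surjective submersion $Y\to M$ and a multiplicative equivariant Hermitian line bundle $L$ on $Y\times_MY$. As in [TX2], choose an invariant multiplicative unitary connection and an equivariant curving $\beta(X)=\beta(0)+\lambda(X)$.

We normalize these so that the equivariant curvature of $L$ at $(y,y')$ is $\beta_{y'}-\beta_y$. Then $D\beta$ descends to a closed equivariant 3-form $\eta$ on $M$. The lines $L_{(y,gy)}$ descend to a flat bundle $L^g$ on $M^g$.

Up to conventions for signs and $2\pi i$, the local complex of [TX2] consists of the $G^g$-equivariant germs $\nu_g:\mathfrak g^g\to\Omega(M^g,L^g)$, with differential
$$D_\eta=\nabla^g-\iota_X+\eta(X).$$

Tu and Xu conjectured flat isomorphisms $L^{ge^S}\cong L^g|_{M^{g,S}}$. In their own example, where $S^1$ acts trivially on $S^1$, the holonomy of $L^g$ is $g^{\pm1}$. So such isomorphisms cannot exist. Instead, over $M^{g,S}$ define
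$$\phi_{g,S}=e^{-\lambda(S)(y)}\cdot\big(\text{parallel transport along }t\mapsto(y,ge^{tS}y)\text{ from }t=1\text{ to }t=0\big).$$
Let $\mathcal A^\infty_G(M,L)$ consist of the invariant families $(\nu_g)$ with
$$\phi_{g,S}\,\nu_{ge^S}(X)=\nu_g(S+X)|_{M^{g,S}}\qquad(S\text{ small}).\tag7$$
Exponential type is defined as before. The comparison below shows that $\phi_{g,S}$ is independent of $y$ and that $D_\eta$ preserves (7).

### Comparison with Section 2

Let $\mathfrak X=[M/G]$. Weight-one bundles are equivariant gerbe modules, that is, bundles $E\to Y$ with associative isomorphisms $E_y\otimes L_{(y,y')}\cong E_{y'}$. Choose a finite invariant cover $(U_a)$ of $M$, and nonzero modules $E_a$ over $U_a$ with invariant compatible unitary connections.

Put $E=\bigoplus_{a\in J}E_a$ and $K=\prod_{a\in J}U(\operatorname{rk}E_a)$. Let $Q_J\to U_J$ be the bundle of block-diagonal unitary frames of $E$ modulo a common scalar, with $k\cdot f=fk^{-1}$. The pairs $(Q_J,G\times K)$ form an atlas.

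The form $\bar F=F-\beta$ descends to $U_J$ and satisfies $[\nabla-\iota_X,\bar F]=-\eta$. Write $m(X)=\mu(X)-\lambda(X)$ for its component of degree zero.

Over $M^g$, the action of $g$ is a parallel section $\hat g$ of $\operatorname{End}(E)\otimes L^g$. The action of $e^S$ on $E$ is $e^{\mu(S)}$ followed by parallel transport along the orbit. Therefore
$$\phi_{g,S}\big(\widehat{ge^S}\big)=\hat g\,e^{m(S)}.\tag8$$
In particular, $\phi_{g,S}$ is independent of $y$.

Let $\ell$ be the normalized trace and put $\mathfrak n=\ker\ell\subset\mathfrak k$. This ideal acts locally freely on $Q_J$.

A frame $f$ is fixed by $(g,k)$ exactly when it lies over $M^g$ and $\hat gf=fk\otimes\varepsilon$ for a unit vector $\varepsilon=\varepsilon(f,g,k)\in L^g$. Taking determinants shows that $\varepsilon$ is parallel. Also $\varepsilon(f,g,zk)=z^{-1}\varepsilon(f,g,k)$.

Such an $f$ is a zero of $(S,T)\in\mathfrak g^g\oplus\mathfrak k^k$ exactly when it lies over $M^{g,S}$ and $T-f^{-1}m(S)f$ is scalar. In that case (8) gives
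$$\phi_{g,S}\,\varepsilon(f,ge^S,ke^T)=e^{-\ell(T-m(S))}\varepsilon(f,g,k).$$
This identity makes (1) equivalent to (7) under the substitution
$$\omega_{(g,k)}(X,T)\otimes\varepsilon=e^{\ell(T-\bar F(X))}\,\nu_g(X).\tag9$$
By descent, as in Corollary 3, formula (9) is a bijection between the weight-one $\mathfrak n$-basic bouquets on $Q_J$ and the families (7) supported in $U_J$. It preserves exponential type. It takes $D$ to $D_\eta$, because $D\ell(\bar F)=-\eta$.

Compose this bijection with the retraction $\Phi_0$ of Lemma 2, using the connection on $Q_J$ induced by $\nabla$. The result is the homotopy equivalence
$$\omega\longmapsto(r_0\omega_{(g,k)})\big(X,f^{-1}\bar F(X)f\big)\otimes\varepsilon .$$
This formula is compatible with enlarging $J$. So it defines a map of sheaves that is a quasi-isomorphism on stalks. Lemma 4 gives
$$H^*(\mathcal A(\mathfrak X,\alpha))\cong H^*(\mathcal A_G(M,L))$$
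for both kinds of coefficients.

The equivariant periodic cyclic homology of the gerbe algebra is the periodic cyclic homology of its crossed product (Brylinski; see [TX2, §3.1]). That crossed product is a twisted convolution algebra of $\mathfrak X$. So Theorems A and B give all of Theorem C except the extension of scalars.

### Extension of scalars

Put $\mathcal O=\mathcal O(G)$ and $\mathcal C=C^\infty(G)$. Put $R=\mathcal O^G=R(G)\otimes\mathbb C$ and $R^\infty=\mathcal C^G$. We use three classical results.

* **(a)** $\mathcal C$ is flat over $\mathcal O$. For a finitely generated $\mathcal O$-module $Q$, an element of $\mathcal C\otimes_{\mathcal O}Q$ vanishes if its Taylor series vanishes at every point of $G$ [Mal, Ch. VI, §1].
* **(b)** For a representation of a compact group, smooth invariants are smooth functions of generating polynomial invariants [Sch]. Smooth covariants are generated over the smooth invariants by polynomial covariants [Po]. We apply this to a compact group embedded in a matrix algebra.
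* **(c)** A smooth function of $t\in\mathbb R$ and parameters can be divided by the generic monic real polynomial in $t$. The quotient and the coefficients of the remainder are smooth, also in the coefficients of the divisor [Mat].

**Lemma 5.** $R^\infty$ is flat over $R$. For a central $\mathbb T$-extension $\tilde H$ of a closed subgroup $H\subset G$, multiplication gives $R^\infty\otimes_RR_1(\tilde H)\cong R_1^\infty(\tilde H)$.

*Proof.* By averaging, $R^\infty\otimes_RN=(\mathcal C\otimes_RN)^G$ for finitely generated $N$.

*Flatness.* Let $N'\subset N$ be finitely generated, and put $Q=\ker(\mathcal O\otimes_RN'\to\mathcal O\otimes_RN)$. Then $Q^G=0$. Choose a finite-dimensional $G$-submodule $W$ generating $Q$. By (a) and averaging, the kernel of $R^\infty\otimes N'\to R^\infty\otimes N$ is the image of $(\mathcal C\otimes W)^G$. By (b), this image is generated by $Q^G=0$.

Now put $N=R_1(\tilde H)$. As a module of covariants it is finite over $R(H)\otimes\mathbb C$, which is finite over $R$ [Se, §3].

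*Surjectivity.* By (b), $R_1^\infty(\tilde H)=C^\infty(H)^H\cdot N$. Also every smooth class function on $H$ has the form $\varphi(\psi_1,\dots,\psi_s)$, where the $\psi_j$ are real generators of $R(H)\otimes\mathbb C$. Each $\psi_j$ satisfies a monic equation with real-valued coefficients in $R$. Apply (c) successively in the $s$ variables. This writes $\varphi(\psi)$ as a polynomial in the $\psi_j$ with coefficients in $R^\infty$.

*Injectivity.* Let $\xi$ lie in the kernel, and let $\mathfrak m\subset R$ be the maximal ideal of some $g\in G$. By (b) and Taylor's formula, $R^\infty=R+\mathfrak m^nR^\infty$. So $\xi\equiv1\otimes f$ modulo $\mathfrak m^n$, for some $f\in N\cap\mathfrak m^nC^\infty(\tilde H)$.

Consider the support of the class of $f$ in $\mathcal O(\tilde H)/\mathfrak m^n\mathcal O(\tilde H)$. It is Zariski closed and invariant under conjugation and under $\mathbb C^\times$. By Taylor expansion it misses $\tilde H$.

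If this support were nonempty, it would contain a semisimple element. The image of that element in $H_{\mathbb C}$ has the same $G$-characters as $g$, hence unimodular eigenvalues. It is therefore conjugate into $H$, so the support would meet $\tilde H$. This is a contradiction.

Thus $f\in\mathfrak m^n\mathcal O(\tilde H)$, and averaging gives $f\in\mathfrak m^nN$. So $\xi\in\mathfrak m^n(R^\infty\otimes N)$ for all $n$ and $g$. By (a), $\xi=0$. ∎

In the atlas $(Q_J)$, a function $f\in R^\infty$ acts on bouquets by multiplication by $f(ge^X)$. A representation $W$ of $G$, with the trivial connection, has Chern form $\chi_W(ge^X)$. So ch is $R(G)$-linear.

By flatness, $Z\mapsto K^*(Z)\otimes_{R(G)}R^\infty$ is a theory. Its map to $H^*(\mathcal A^\infty(Z))$ is bijective on points, by (2) and Lemma 5. Lemma 4 completes the proof of Theorem C. ∎

## 6. Proof of Theorem D

Brylinski's conjecture identifies $HH_k(C^\infty(M)\rtimes G)$, locally over $M/G$, with the basic relative $k$-forms on $\Lambda=\{(g,v):gv=v\}$. Relative forms are smooth families of forms on $M$ parametrized by $G$, taken modulo the differential ideal generated by the functions vanishing on $\Lambda$. The basic ones form a subspace.

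Let $G=SU(2)$ and $M=\mathbb H^2\cup\{\infty\}$. The action is free away from the two fixed points, so
$$\Lambda=(\{1\}\times M)\cup(G\times\{0,\infty\}).$$
The differential ideal contains $f(g)\,dw$ whenever $f(1)=0$ and $w$ vanishes at the fixed points. Hence relative 2-forms are determined by their restriction to $g=1$. In particular, no nonzero one is supported at the single point $0\in M$. We construct a nonzero Hochschild class with that support.

We have $\mathbb H^2\otimes_{\mathbb R}\mathbb C\cong(\mathbb C^2)^4$. Let $z_1,\dots,z_4$ be the corresponding $\mathbb C^2$-valued coordinates, and let $\langle\, ,\rangle$ be the determinant pairing. Put
$$\omega(X)=\sum_{\sigma\in S_4}\operatorname{sgn}(\sigma)\,\langle z_{\sigma1},z_{\sigma2}\rangle\,\langle X\,dz_{\sigma3},dz_{\sigma4}\rangle .$$
This is an equivariant 2-form. Since $\langle X\cdot,\cdot\rangle$ is symmetric, its component in $dz_3\,dz_4$ is $4\langle z_1,z_2\rangle\langle X\,dz_3,dz_4\rangle\ne0$. Also $\iota_X\omega(X)=0$, because the contracted expression alternates over three vectors in $\mathbb C^2$.

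Multiply $\omega$ by an invariant cutoff equal to $1$ near $0$. Take this germ at $g=1$, and take zero at every other $g$. Since $M^g$ is finite for $g\neq1$, this is a bouquet. By Theorem B it defines a class in $HH_2$.

On the free locus, apply Lemma 2 with $\mathfrak n=\mathfrak g$ and $u=0$. The retraction evaluates at $X=0$, where $\omega$ vanishes. So the class is supported at $0\in M$.

Suppose the class were zero. Taking linear terms in $X$ gives an invariant 3-form $\zeta$ near $0$ with $\iota_X\zeta=\omega(X)$. Take the part of its Taylor series that has degree one in each pair $(z_i,dz_i)$, and antisymmetrize over $i$. These operations commute with $G$ and with $\iota_X$, and they fix $\omega$.

The resulting 3-form is a nonzero invariant vector in
$$\mathbb C^2\otimes\operatorname{Sym}^3\mathbb C^2=\operatorname{Sym}^4\mathbb C^2\oplus\operatorname{Sym}^2\mathbb C^2 .$$
There is no such vector, so the class is nonzero. Thus $HH_2$ and the basic relative 2-forms are not isomorphic, even as $C^\infty(M)^G$-modules. ∎
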